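\documentclass[12pt,a4paper]{article}
\usepackage{amsmath, amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{definition}[theo]{Definition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{example}[theo]{Example}
\newtheorem{ass}[theo]{Assumption}
\numberwithin{equation}{section}
\newenvironment{proof}{\noindent {\bf Proof }}{\hfill $\bullet$ \vspace{0.25cm}}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\dtv{d_{\rm TV}}
\def\tmix{t_{\rm mix}}
\def\Var{{\rm Var}}
\def\KL{{\rm KL}}

\title{Cutoff for interacting particle systems without reversibility or monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
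We consider translation invariant particle systems of finite range on the torus $(\Z/L\Z)^d$ in which every change of a single spin has positive rate. They need not be reversible or monotone. We prove that a mixing time of order $\log L$ implies total variation cutoff for all such systems in dimension one, and in any dimension for all such systems which preserve a finite range Gibbs measure. This establishes, for these two classes, the general lattice form of a conjecture of Peres. In any dimension and for an arbitrary stationary measure, we prove that cutoff follows from a uniform logarithmic Sobolev inequality, and also from a Wasserstein contraction at one fixed time. The window is $O(\log\log L)$, and the location is given by a decay rate of the infinite system.
\end{abstract}

\section{Introduction}

We consider Markov processes on configurations of the torus $\T_L=(\Z/L\Z)^d$, with a finite set of symbols, which evolve by local updates at translation invariant rates. Such a process has {\it cutoff} if its worst case total variation distance from stationarity falls from nearly one to nearly zero during a time which is negligible compared with the mixing time.

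Peres conjectured that the Glauber dynamics of the Ising model on transitive graphs has cutoff whenever its mixing time is logarithmic in the volume, see Conjecture 1 in Levin, Luczak and Peres (2010), \cite{LLP}. The heuristic reason is that distant regions relax almost independently. This reason involves neither detailed balance nor an order on the spins. It leads to the following general lattice form of the conjecture: {\it does logarithmic mixing on $\T_L$ imply cutoff for every local dynamics with positive rates?} The question includes driven lattice gases with creation and annihilation, and asynchronous noisy automata, whose stationary measures are usually unknown.

Lubetzky and Sly (2013), \cite{LS1}, proved cutoff for the Ising model on $\T_L$ under strong spatial mixing, using monotonicity and logarithmic Sobolev inequalities. In Lubetzky and Sly (2014), \cite{LS2}, monotonicity is replaced by the existence of a grand coupling under which all initial conditions coalesce exponentially fast. This covers other Glauber dynamics at high enough temperature. Their information percolation method, \cite{LS3}, has recently been developed for the Potts model by Yang and Sly (2026), \cite{YS}. Among irreversible lattice systems, cutoff is known for particular attractive models, see Cox, Peres and Steif (2016), \cite{CPS}, and Tran, \cite{Tr}. General criteria based on non-negative curvature are due to Salez (2024), \cite{Sa}, Pedrotti and Salez (2025), \cite{PS1}, and Okamura (2026), \cite{Ok}; see also the local product condition of Pedrotti and Salez (2026), \cite{PS2}. For positive rate systems with a stationary product measure, Marcovici and Taati (2026), \cite{MT}, have shown that finite regions mix in logarithmic time.

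We answer the above question in the affirmative for all systems in dimension one, and in every dimension for all systems which preserve a finite range Gibbs measure. For $d\ge2$ and a general stationary measure we need more than logarithmic mixing, namely that a local perturbation of the stationary measure relaxes at a speed which is uniform in $L$. This holds under a uniform logarithmic Sobolev inequality, so such an inequality is by itself sufficient for cutoff. In particular, cutoff holds for every positive rate system which preserves a product measure, however strong its interactions.

We construct no grand coupling. Instead we reveal all the updates outside a ball, and we ask how much the final configuration then tells about the initial spin at the center. The proof has two parts. In the first part we show that this information decays exponentially. By positivity, a change of a few spins can be imitated by the noise of the dynamics. The noise has a volume order of independent components, whereas the revealed updates add only a surface order of information, so most components leave no trace. In the second part we show that, for a quadratic measure of information, running the dynamics for a short time is at least as destructive as erasing randomly chosen shells. This reduces the distance from stationarity to a single local quantity.

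Several ingredients come from earlier work. The reduction to boxes of polylogarithmic size follows the plan of \cite{LS1}. Comparisons of volume and surface terms in an entropy go back to Holley (1971), \cite{Ho}. The comparison of a channel with an erasure channel is due to Polyanskiy and Wu, \cite{PW}; see also Abbe and Boix-Adser\`a (2020), \cite{AB}, and, for the role of the Hellinger diameter, Ordentlich and Polyanskiy (2022), \cite{OP}. We include a short proof of the version that we need. Splitting the sites into sparse, conditionally independent classes is the coding device of Besag (1974), \cite{Be}, which is used for non-asymptotic bounds in L\"ocherbach and Orlandi (2011), \cite{LO}. In dimension one and in discrete time, B\'erard, \cite{Ber}, obtained local couplings from exponential ergodicity and positive rates.

The paper is organized as follows. Section 2 defines the systems and gives examples. Section 3 states the main results. Section 4 contains the estimate at one finite scale, and Section 5 the contraction inequalities which follow from it. The two main theorems are proved in Sections 6 and 7. Section 8 lists what remains open. The appendix, Section 9, collects some tools.

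\section{Particle systems with positive rates}

Let $\cA$ be a finite set with at least two elements. The sites are the points of $\Z^d$ or of $\T_L$, with the maximum norm. We write $V_i(r)$ for the ball of center $i$ and radius $r$, $V(r)=V_0(r)$, and $\Gamma^{+r}=\bigcup_{i\in\Gamma}V_i(r)$. The restriction of a configuration $x$ to $\Gamma$ is $x|_\Gamma$. The letters $c,C$ denote positive constants which depend only on the system and may change from line to line.

Fix an integer $R\ge1$ and a finite family $\cM$ of maps $m:\cA^{V(R)}\to\cA^{V(R)}$, with rates $c_m>0$. Let $m_i$ be the translate of $m$ acting on $V_i(R)$. We study the generator
\begin{equation}\label{gen}
\cL f(x)=\sum_i\sum_{m\in\cM}c_m\,[f(m_ix)-f(x)]
\end{equation}
and its semigroup $P_t$, on $\Z^d$ and on $\T_L$ for $L>2R$; see Liggett (1985), \cite{Li}. The {\it reset to $a$} is the map which writes $a$ at the center and changes nothing else. The following assumption is in force throughout.

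\begin{ass}\label{pos} {\bf (Positivity)}
For every $a\in\cA$ the reset to $a$ belongs to $\cM$. We denote by $b>0$ the smallest rate of a reset.
\end{ass}

Any translation invariant generator of finite range in which all single spin changes have positive rates can be written in this way. Indeed, one subtracts resets of a small rate and uses one map for each remaining local transition. On $\T_L$ the process is irreducible, and we call $\pi_L$ its stationary measure.

We use the graphical construction. Let $\omega$ be a Poisson process of {\it updates} $(i,s,m)$, with intensity $c_m\,ds$ for each $i$ and $m$. Such an update applies $m_i$ at time $s$. Its {\it center} is $i$ and its {\it box} is $V_i(R)$. We denote by $\omega_\Gamma[s,t]$ the updates with center in $\Gamma$ and time in $[s,t]$, and by $X^x_t$ the process started from $x$. The {\it truncated} configuration $X_t^{x,r}$ is defined site by site: $X_t^{x,r}(i)$ is the value obtained at $i$ when only the updates with box contained in $V_i(r)$ are applied. It is a function of $x|_{V_i(r)}$ and $\omega_{V_i(r)}[0,t]$.

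A {\it chain from $i$} is a sequence of updates, with increasing times or with decreasing times, such that the first box contains $i$ and consecutive boxes intersect.

\begin{lemma}\label{speed}
There is $v\ge R$ such that, if $r\ge v(1+t)$, then with probability at least $1-e^{-r}$ all boxes of all chains from $i$ in $[0,t]$ are contained in $V_i(r)$.
\end{lemma}

\begin{proof}
A chain leaving $V_i(r)$ has at least $k=\lfloor r/2R\rfloor+1$ updates. The expected number of chains of $k$ updates is at most $2(Ct)^k/k!\le 2(eCt/k)^k$. This is at most $e^{-r}$ if $v$ is large.
\end{proof}

The lemma does not use positivity. On its event, $X^x_t(i)=X_t^{x,r}(i)$ for all $x$. If its event holds for every $i\in\Gamma$, then $X^x_t$ does not change outside $\Gamma^{+r}$ when $x$ is modified in $\Gamma$ or the updates centered in $\Gamma$ are deleted.

We compare laws by the total variation distance $\dtv\in[0,1]$ and by the Le Cam divergence
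$$\Delta(\mu,\nu)=\frac12\int\frac{(d\mu-d\nu)^2}{d\mu+d\nu}.$$
When the arguments are random elements, we mean their laws. The properties of $\Delta$ are listed in Lemma \ref{lecam}. In particular $\dtv^2\le\Delta\le\dtv$, and $\Delta$ is Lipschitz with respect to $\dtv$.

\begin{definition} {\bf The observations}\\
For a finite set $\Gamma$ let
$$Z^x(t,\Gamma)=\big(X^x_t,\ \omega_{\Gamma^c}[0,t]\big).$$
Given $r\ge v(1+t)$, its local version is
$$O^x(t,\Gamma)=\big(X^{x,r}_t|_{\Gamma^{+r}},\ \omega_{\Gamma^{+2r}\setminus\Gamma}[0,t]\big).$$
\end{definition}

Note that $O^x(t,\Gamma)$ depends on $x$ and $\omega$ only inside $\Gamma^{+2r}$.

\begin{lemma}\label{local}
\begin{itemize}
\item[(a)] Outside an event of probability at most $|\Gamma^{+r}|e^{-r}$, $O^x(t,\Gamma)$ is a restriction of $Z^x(t,\Gamma)$, and $Z^x(t,\Gamma)$ is a function of $O^x(t,\Gamma)$, of $x|_{\Gamma^c}$ and of the updates centered outside $\Gamma^{+2r}$. Hence, if $x=y$ outside $\Gamma$, replacing the pair $(Z^x,Z^y)$ by $(O^x,O^y)$ changes $\dtv$ and $\Delta$ by at most $C|\Gamma^{+r}|e^{-r}$.
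\item[(b)] Suppose that the sets $\Gamma_1^{+2r},\dots,\Gamma_k^{+2r}$ are disjoint. Then the $O^x(t,\Gamma_j)$ and the updates centered outside $\bigcup_j\Gamma_j^{+2r}$ are independent. Together with the values of $x$ outside $\bigcup_j\Gamma_j$, they determine $X_t^{x,r}$ and all updates in $[0,t]$ centered outside $\bigcup_j\Gamma_j$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply Lemma \ref{speed} at every site of $\Gamma^{+r}$. Outside $\Gamma^{+r}$ one can then compute $X_t^x$ with a fixed symbol in $\Gamma$ and without the updates centered in $\Gamma$. For (b), the observations use disjoint sets of updates, and $V_i(r)$ meets no $\Gamma_j$ when $i\notin\bigcup_j\Gamma_j^{+r}$.
\end{proof}

We end the section with two irreversible examples.

\begin{example}\label{ex1}
Let $\cA=\Z/3\Z$ and let $e$ be a unit vector. At rate $K$ replace $x(i)$ by $x(i)+x(i-e)x(i+e)$, and at rate one resample $x(i)$ uniformly. The first map is a bijection, so the uniform measure is stationary for every $K>0$.
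\end{example}

\begin{example}\label{ex2}
Let $d=2$ and $\cA=\{-1,1\}$. Flip $x(i)$ at rate
$$\exp\{-2\beta x(i)[x(i+e_1)+x(i+e_2)]\}.$$
This dynamics, due to K\"unsch (1984), \cite{Ku}, preserves the Ising measure at inverse temperature $\beta$. One may add to it, at any rate, other local dynamics which preserve that measure, such as Kawasaki exchanges.
\end{example}

\section{Main results}

Define
$$\delta_L(t)=\max_x\dtv(X^x_t,\pi_L),\qquad \tmix^L(\varepsilon)=\inf\{t:\delta_L(t)\le\varepsilon\}$$
for the process on $\T_L$. Cutoff means that $\tmix^L(\varepsilon)/\tmix^L(1-\varepsilon)\to1$ as $L\to\infty$, for every $\varepsilon\in(0,1)$. Write $x\sim y$ if $x$ and $y$ differ only at the origin. For the process on $\Z^d$ put
\begin{equation}\label{G}
G(t)=\sup_{x\sim y}\Delta(X^x_t,X^y_t).
\end{equation}
If $\pi$ is a law and $\zeta$ is a configuration on a finite set, let $\pi^\zeta$ be the law of a sample of $\pi$ whose spins on that set have been overwritten by $\zeta$. We consider two conditions on the process on $\Z^d$. In each of them $C<\infty$ and $\kappa\in(0,1]$ are some constants, and the bound is required for all $\rho\ge1$ and $t\ge0$.

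\begin{ass}\label{F} {\bf (Local forgetting)} For all $x,y$,
$$\dtv\big(X^x_t|_{V(\rho)},X^y_t|_{V(\rho)}\big)\le C\rho^Ce^{-t^\kappa}.$$
\end{ass}

\begin{ass}\label{R} {\bf (Return to stationarity)} There is a stationary measure $\pi$ such that, for every configuration $\zeta$ on a subset of $V(\rho)$,
$$\dtv(\pi^\zeta P_t,\pi)\le C\rho^Ce^{-t^\kappa}.$$
\end{ass}

Assumption \ref{R} implies Assumption \ref{F}, with a smaller $\kappa$. To see this, take $\zeta=x|_{V(\rho+r)}$ with $r=v(1+t)$ and use Lemma \ref{speed}. Under Assumption \ref{F} the stationary measure $\pi$ on $\Z^d$ is unique, and therefore translation invariant.

\begin{theo}\label{main1} {\bf (Cutoff)}
Suppose that Assumption \ref{R} holds, or that $d=1$ and Assumption \ref{F} holds. Then the limit
$$\lambda=\lim_{t\to\infty}-\frac1t\log G(t)$$
exists in $(0,\infty]$, and the processes on $\T_L$ have cutoff. Moreover, for every $\varepsilon\in(0,1)$,
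$$\lim_{L\to\infty}\frac{\tmix^L(\varepsilon)}{\log L}=\frac d\lambda,\qquad
\limsup_{L\to\infty}\frac{|\tmix^L(\varepsilon)-\tmix^L(1-\varepsilon)|}{\log\log L}\le\frac{28d}\lambda .$$
\end{theo}

We say that the system {\it preserves a Gibbs measure} if there is a real function $H$ of finitely many spins such that, for all large $L$, $\pi_L(x)$ is proportional to $\exp\{-\sum_{i\in\T_L}H(x(i+\cdot))\}$. We denote relative entropy by $\KL$.

\begin{theo}\label{main2} {\bf (Sufficient conditions)}
The conclusions of Theorem \ref{main1} hold in each of the following cases. The inequalities are required for all large $L$, with constants independent of $L$.
\begin{itemize}
\item[(a)] $d=1$ and $\tmix^L(1/4)\le(\log L)^{C_0}$.
\item[(b)] The system preserves a Gibbs measure and $\tmix^L(1/4)\le(\log L)^{C_0}$.
\item[(c)] $\KL(\nu P_t\,|\,\pi_L)\le Ce^{-ct}\,\KL(\nu\,|\,\pi_L)$ for all laws $\nu$ and all $t\ge0$.
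\item[(d)] There are $t_0>0$ and $\theta<1$ such that, whenever $x\sim y$ on $\T_L$, some coupling of $X^x_{t_0}$ and $X^y_{t_0}$ has expected Hamming distance at most $\theta$.
\end{itemize}
\end{theo}

\begin{cor}\label{cor}
Suppose that the system, or the heat bath dynamics of $\pi_L$, satisfies a logarithmic Sobolev inequality with a constant independent of $L$. Then the system has cutoff. In particular, cutoff holds for every positive rate system which preserves a product measure, or the two dimensional Ising measure with $0\le\beta<\beta_c$.
\end{cor}

This covers Example \ref{ex1} for all $K$ and Example \ref{ex2} for all $0\le\beta<\beta_c$.

\begin{rem}
\begin{enumerate}
\item We do not prove that $\lambda<\infty$ for every irreversible system. Cutoff is proved in both cases. For reversible single site dynamics, $\lambda<\infty$ follows from the lower bound of Hayes and Sinclair (2007), \cite{HS}.
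\item Positivity cannot be omitted from Theorem \ref{main1}. The dynamics on $\{-1,1\}^\Z$ which flips each pair of neighbors at rate one satisfies Assumption \ref{F}, but on a cycle it conserves the product of all spins.
\end{enumerate}
\end{rem}

\section{Information inequalities at one scale}

In this section and the next one we work on $\Z^d$, under the hypotheses of Theorem \ref{main1}.

\subsection{Preliminaries}

Define
\begin{equation}\label{g}
g(t,D)=\sup_{x\sim y}\Delta\big(Z^x(t,V(D)),Z^y(t,V(D))\big).
\end{equation}
By data processing, $g$ is non-increasing in each variable and $G(t)\le g(t,D)$. If $x=y$ outside a finite set $\Sigma$ and $\Gamma\supset\Sigma^{+D}$, then changing one spin at a time and using \eqref{chain} gives
\begin{equation}\label{many}
\Delta\big(Z^x(t,\Gamma),Z^y(t,\Gamma)\big)\le2|\Sigma|^2g(t,D).
\end{equation}

For the rest of this section $u$ is a large parameter and
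$$r=\lceil v(1+u)\rceil,\qquad \ell=\lceil\exp(u^{\kappa/2})\rceil,\qquad n_0=u^{\kappa/4},$$
where $\kappa$ is small enough to serve in all the assumptions in use. We call two configurations {\it close} if they differ at no more than $n_0$ sites, all of them in $V(3r)$. Put
$$\Phi(x)=\max_{y\text{ close to }x}\dtv\big(O^x(u,V(2\ell)),O^y(u,V(2\ell))\big).$$
This is a function of $x|_{V(3\ell)}$ with values in $[0,1]$.

\subsection{Small changes of a stationary configuration}

\begin{lemma}\label{area}
For large $u$ we have $\int\Phi\,d\pi\le u^{-4d}$.
\end{lemma}

\begin{proof}
Fix $x$. Let $\Lambda=V(\ell)$, $Z=Z^x(u,\Lambda)$ and $O=O^x(u,\Lambda)$. Let $\Pi$ be the set of $i\in7r\Z^d$ with $V_i(3r)\subset\Lambda$, so that $|\Pi|\ge c(\ell/r)^d$. The variables
$$W_i=\omega_{V_i(3r)}[0,1],\qquad i\in\Pi,$$
are independent. Let $W$ denote their collection, and let $I$ denote mutual information.

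{\it Step 1: most of the $W_i$ are almost independent of $Z$.}
The observation $O$ has three parts: the configuration $Y=X_u^{x,r}|_{V(\ell-r)}$, the spins in the annulus $V(\ell+r)\setminus V(\ell-r)$, and some updates centered outside $\Lambda$. The second part has entropy at most $Cr\ell^{d-1}$. The third part is independent of $(W,Y)$, which is a function of the updates centered in $\Lambda$. Hence
$$I(W;O)\le Cr\ell^{d-1}+I(W;Y).$$
By the Markov property at time one, Assumption \ref{F} and Lemma \ref{speed}, the expected total variation distance between the law of $Y$ given $W$ and the law of $Y$ is at most
$$C\ell^Ce^{-(u-1)^\kappa}+C\ell^de^{-r}\le1/\ell .$$
By Fano's inequality, the entropies of two laws on a set of $N$ points differ by at most $\dtv\cdot\log N+\log2$. Thus $I(W;Y)\le C\ell^{d-1}$. Since the $W_i$ are independent,
\begin{equation}\label{surface}
\sum_{i\in\Pi}I(W_i;O)\le I(W;O)\le Cr\ell^{d-1}.
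\end{equation}

Let $\alpha_i$ be the total variation distance between the law of $Z$ given $W_i$ and the law of $Z$. Define $\alpha_i'$ in the same way with $O$ in place of $Z$. If $B$ is the exceptional event of Lemma \ref{local}(a), then $\alpha_i\le\alpha_i'+\P(B\,|\,W_i)+\P(B)$. Pinsker's inequality gives $\E(\alpha_i')^2\le I(W_i;O)/2$. From \eqref{surface} we obtain
\begin{equation}\label{alpha}
\frac1{|\Pi|}\sum_{i\in\Pi}\E\alpha_i^2\le\frac{Cr^{d+1}}\ell .
\end{equation}

{\it Step 2: the noise imitates a small change.}
Suppose that $y$ differs from $x$ on a set $\Sigma\subset V_i(3r)$ with $|\Sigma|\le n_0$. Let $\tau=u^{-4d-1}$. For each $j\in\Sigma$, add to $\omega$ one reset of $j$ to $y(j)$, at an independent uniform time in $[0,\tau]$. The law of the enlarged process has density
$$\varphi=\prod_{j\in\Sigma}\frac{N_j}{\E N_j}$$
with respect to the law of $\omega$, where $N_j$ is the number of resets of $j$ to $y(j)$ in $[0,\tau]$. The density $\varphi$ is a function of $W_i$, and
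$$\E\varphi^2\le\Big(1+\frac1{b\tau}\Big)^{n_0}\le\ell^{1/2}$$
for large $u$. With probability at least $1-Cn_0\tau$, no original update in $[0,\tau]$ has a box meeting $\Sigma$. In that case the enlarged process started from $x$ coincides, from time $\tau$ on, with the original process started from $y$. The updates centered outside $\Lambda$ have not been altered. Therefore
$$\dtv\big(Z^x(u,\Lambda),Z^y(u,\Lambda)\big)\le Cn_0\tau+\E[\varphi\alpha_i]\le Cn_0\tau+\ell^{1/4}(\E\alpha_i^2)^{1/2}.$$

{\it Step 3: averaging.}
Since $V_i(2\ell)\supset\Lambda$, the last bound also holds with $V_i(2\ell)$ in place of $\Lambda$. By Lemma \ref{local}(a) it bounds $\Phi(x(i+\cdot))$, up to an error $C\ell^de^{-r}$. We average over $i$, use \eqref{alpha}, and integrate $x$ with respect to the translation invariant measure $\pi$. This gives
$$\int\Phi\,d\pi\le Cn_0\tau+Cr^{(d+1)/2}\ell^{-1/4}+C\ell^de^{-r}\le u^{-4d}.$$
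\end{proof}

\subsection{Arbitrary initial configurations}

\begin{prop}\label{seed}
For large $u$ we have $g(3u,2\ell)\le Cu^{-3d}$.
\end{prop}

\begin{proof}
Let $s=(\log u)^{2/\kappa}$ and $r'=\lceil v(1+s)\rceil$. Both $e^{-s^\kappa}$ and $e^{-r'}$ are eventually smaller than every negative power of $u$, and $2|V(r')|\le n_0$. Consider the pseudo-metric
$$T(z,z')=\dtv\big(Z^z(u,V(2\ell)),Z^{z'}(u,V(2\ell))\big).$$
Call a random configuration {\it typical} if its law on $V(3\ell)$ is within total variation distance $u^{-4d}$ of that of $\pi$. Suppose that $z$ is typical, and that $z'$ is close to $z$ with probability at least $1-u^{-4d}$. Then Lemmas \ref{local}(a) and \ref{area} give
\begin{equation}\label{step}
\E\, T(z,z')\le Cu^{-4d},
\end{equation}
whatever the dependence between $z$ and $z'$.

Let $x\sim y$. Suppose that the two processes are coupled up to time $u+s$, with the same updates outside $V(2\ell)$, and that they reach $z$ and $z'$. By the Markov property and convexity,
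$$\dtv\big(Z^x(2u+s,V(2\ell)),Z^y(2u+s,V(2\ell))\big)\le\E\, T(z,z').$$
Since $\Delta\le\dtv$ and $s\le u$, it is enough to find such a coupling with $\E\, T(z,z')\le Cu^{-3d}$. Up to time $u$ we use the same updates everywhere. The configurations $w=X^x_u$ and $w'=X^y_u$ then agree outside $V(r)$, except with probability $e^{-r}$.

{\it Case 1: Assumption \ref{R} holds.}
Enumerate $V(r)$ as $i_1,\dots,i_N$ and fix a symbol $a$. Let $w_j$ be $w$ with the spins at $i_1,\dots,i_j$ overwritten by $a$, and define $w_j'$ in the same way. Thus $w_0=w$ and $w'_0=w'$, while $w_N=w'_N$ except with probability $e^{-r}$. Apply the same updates of $[u,u+s]$ to all these configurations, and call the results $z_j$ and $z'_j$.

By Lemma \ref{speed}, $z_{j-1}$ and $z_j$ agree outside $V_{i_j}(r')$ except with probability $e^{-r'}$, and then they are close. Moreover, every $z_j$ is typical. Indeed, the law of $w$ on $V(4\ell)$ is within $C\ell^Ce^{-u^\kappa}$ of $\pi$. Truncation at range $r$ then shows that the law of $z_j$ on $V(3\ell)$ is within $C\ell^Ce^{-u^\kappa}+C\ell^de^{-r}$ of $\pi^\zeta P_s$, where $\zeta$ equals $a$ on $\{i_1,\dots,i_j\}$. By Assumption \ref{R}, the latter law is within $Cr^Ce^{-s^\kappa}$ of $\pi$.

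The same statements hold for the $z'_j$. We sum \eqref{step} along the path $z_0,\dots,z_N,z'_N,\dots,z'_0$. Since $N\le Cu^d$, we get $\E\, T(z_0,z'_0)\le Cu^{-3d}$.

{\it Case 2: $d=1$ and Assumption \ref{F} holds.}
Condition on the evolution up to time $u$, and let $\Gamma=V(r+r')$. The configurations $X_s^{w,r'}|_{V(r)}$ and $X_s^{w',r'}|_{V(r)}$ are functions of the updates centered in $\Gamma$. By Assumption \ref{F} and Lemma \ref{speed}, their laws are within $Cr^Ce^{-s^\kappa}+Cre^{-r'}$ of each other. During $[u,u+s]$, couple the two families of updates centered in $\Gamma$ so that these configurations agree with maximal probability. Outside $\Gamma$ use common updates, independent of this coupling.

By Lemma \ref{speed}, with probability at least $1-u^{-4d}$ the resulting configurations $z,z'$ agree both on $V(r)$ and outside $V(r+2r')$. They then differ at no more than $4r'$ sites, so they are close. The configuration $z$ has the law of $X^x_{u+s}$, which is typical by Assumption \ref{F}. Now \eqref{step} applies.
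\end{proof}

\section{Contraction inequalities}

\subsection{Exponential decay}

\begin{lemma}\label{submult}
If $r\ge v(1+t)$, then for all $s,D\ge0$,
$$g(t+s,D+r)\le e^{-r}+4|V(r)|^2g(t,D)\,g(s,D).$$
\end{lemma}

\begin{proof}
Let a uniform sign $\xi$ choose between two initial configurations $x\sim y$. We use the notation $\cI$ of \eqref{info}. Let $\Gamma=V(D+r)$ and
$$S=\big(X_t|_{V(r)^c},\,\omega_{\Gamma^c}[0,t]\big),\quad U=X_t|_{V(r)},\quad Y=\big(X_{t+s},\,\omega_{\Gamma^c}[t,t+s]\big).$$
Lemma \ref{speed} gives $\cI(S)\le e^{-r}$, and $\cI(S,U)\le g(t,D)$ by monotonicity of $g$. By \eqref{many}, for fixed $S$ the laws of $Y$ for any two values of $U$ have divergence at most $2|V(r)|^2g(s,D)$. Since $Z(t+s,\Gamma)$ is a function of $(S,Y)$, the claim follows from \eqref{one}.
\end{proof}

For the moment we define $\lambda$ by
\begin{equation}\label{lambda}
\lambda=\limsup_{t\to\infty}\Big(-\frac1t\log\inf_Dg(t,D)\Big).
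\end{equation}
Corollary \ref{rate} shows that this is the constant of Theorem \ref{main1}.

\begin{prop}\label{decay}
We have $\lambda>0$. For every $\gamma\in(0,\lambda)$ there is $C_\gamma$ such that
$$g(t,D)\le C_\gamma e^{-\gamma t}\qquad\text{whenever }D\ge C_\gamma(1+t).$$
\end{prop}

\begin{proof}
Let $M\ge2v$ and $\varepsilon=\frac18(27M)^{-2d}$. Let $t_0\ge1$ be so large that $e^{-Mt/2}\le\frac12\varepsilon t^{-2d}$ for all $t\ge t_0$. Suppose that, for some $\gamma\in(0,M/2]$ and some $D_0$,
\begin{equation}\label{start}
g(t_0,D_0)\le\varepsilon t_0^{-2d}e^{-\gamma t_0}.
\end{equation}
We claim that
\begin{equation}\label{induct}
g(t,D_0+3Mt)\le\varepsilon t^{-2d}e^{-\gamma t}\qquad\text{for }t=nt_0,\ n\ge1.
\end{equation}
For $n\ge2$, split $t$ into two multiples of $t_0$ which both lie in $[t/3,2t/3]$. Apply Lemma \ref{submult} with $D=D_0+2Mt$ and $r=Mt$. By induction, the left side of \eqref{induct} is at most
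$$e^{-Mt}+4(3Mt)^{2d}\varepsilon^2(t/3)^{-4d}e^{-\gamma t}.$$
Each term is at most half of the right side of \eqref{induct}. This proves the claim. The bound in the statement follows, for this $\gamma$, by monotonicity of $g$.

Proposition \ref{seed} gives \eqref{start} with $M=2v$, $t_0=3u$ and $\gamma=1/t_0$, for large $u$. Hence $\lambda>0$. For any $\gamma<\lambda$, take $M=2\max(v,\gamma)$. Then \eqref{lambda} gives \eqref{start} for arbitrarily large $t_0$.
\end{proof}

\subsection{Removing the revealed updates}

We now compare $g$ with the local quantity
$$h(t,\rho)=\sup_{x,y}\Delta\big(X^x_t|_{V(\rho)},X^y_t|_{V(\rho)}\big).$$
It is continuous in $t$, and it is non-increasing in $t$ by convexity. Also $h(0,\rho)=1$. If $v(1+t)\le r\le\rho$, then changing the spins of $V(\rho+r)$ one at a time gives
\begin{equation}\label{hG}
h(t,\rho)\le C\rho^{2d}G(t)+C\rho^de^{-r}.
\end{equation}
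The next proposition is a converse bound, at the price of a short delay $s$.

\begin{prop}\label{shell}
There is $C_1$ with the following property. Let $r\ge v(1+t+s)$ be a large integer, let $\rho=20r^2$, and suppose that
$$\eta:=C_1\rho^{2d}\big(g(s,r)+e^{-r}\big)\le\tfrac12 .$$
Then
$$g(t+s,\rho)\le\eta\,h(t,\rho)+2^{1-r}.$$
\end{prop}

\begin{proof}
Let a uniform sign $\xi$ choose between $x\sim y$. Let $z$ be the configuration at time $t$, truncated at range $r$. Let $z'$ be obtained from $z$ by the evolution during $[t,t+s]$, again truncated at range $r$. On $V(\rho+r)$, $z'$ equals the true configuration at time $t+s$, except with probability $C\rho^de^{-r}$. By Lemma \ref{local}(a), it is enough to bound
$$\cI\big(z',\,\omega_{V(\rho)^c}[0,t+s]\big),$$
at the cost of an error $C\rho^de^{-r}$.

Consider the ball $\Sigma_0=V(r)$ and the shells
$$\Sigma_j=\{i:10jr<\|i\|\le10jr+2r\},\qquad 1\le j\le r.$$
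The sets $\Sigma_j^{+3r}$, $0\le j\le r$, are disjoint and contained in $V(\rho)$. Let $U_j=z|_{\Sigma_j}$. Let $Y_j$ be the local observation $O^z(s,\Sigma_j^{+r})$, built from the updates of $[t,t+s]$. Finally, let $S$ consist of
\begin{itemize}
\item the configuration $z$ outside $\bigcup_j\Sigma_j$,
\item the updates $\omega_{V(\rho)^c}[0,t]$,
\item the updates of $[t,t+s]$ centered outside $\bigcup_j\Sigma_j^{+3r}$.
\end{itemize}
By Lemma \ref{local}(b), the quantity to be bounded is at most $\cI(S,Y_0,\dots,Y_r)$. Given $(\xi,S,U_0,\dots,U_r)$, the $Y_j$ are independent, and the law of $Y_j$ depends only on $(S,U_j)$. By \eqref{many} and Lemma \ref{local}(a), the laws of $Y_j$ for two values of $U_j$ have divergence at most
$$2|\Sigma_j|^2g(s,r)+C\rho^de^{-r}\le\eta/2$$
if $C_1$ is large. Lemma \ref{erase} therefore gives the upper bound
$$\sum_{J\subset\{0,\dots,r\}}\eta^{|J|}(1-\eta)^{r+1-|J|}\;\cI\big(S,(U_j)_{j\in J}\big).$$
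We distinguish three kinds of sets $J$.

If $0\notin J$, the information is zero, because $z$ does not depend on $\xi$ outside $V(r)$.

Suppose that $0\in J$ and that $j\notin J$ for some $j\ge1$. The pair $(\xi,z|_{V(10jr)})$ is a function of $\xi$ and $\omega_{V(10jr+r)}[0,t]$. The configuration $z$ outside $V(10jr+2r)$ and the updates contained in $S$ are functions of the remaining updates. They are thus jointly independent of this pair. As $U_j$ is not observed, the information is at most
$$\cI(z|_{V(10jr)})\le h(t,\rho)+C\rho^de^{-r}.$$
The sets of this kind have total weight at most $\eta$.

The remaining set $J=\{0,\dots,r\}$ has weight at most $2^{-r}$, and $\cI\le1$. Since $C\rho^de^{-r}\le2^{-r}$ for large $r$, the proposition follows.
\end{proof}

\begin{cor}\label{rate}
As $t\to\infty$, $-t^{-1}\log G(t)$ converges to the constant $\lambda$ of \eqref{lambda}.
\end{cor}

\begin{proof}
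The lower limit is at least $\lambda$, by $G\le g$ and Proposition \ref{decay}. Suppose that $\lambda<\infty$. For large $t$, Proposition \ref{shell} applies with $r=\lceil t^2\rceil$ and $s=\sqrt t$. Together with \eqref{lambda} and \eqref{hG} it gives
$$e^{-(\lambda+o(1))t}\le g(t+\sqrt t,\rho)\le Ct^{8d}G(t)+C2^{-t^2}.$$
So the upper limit is at most $\lambda$.
\end{proof}

\section{Proof of Theorem \ref{main1}}

Put
$$r=\lceil(\log L)^2\rceil,\qquad\rho=20r^2,\qquad t^*=(\log L)^{3/2}.$$
We write $\epsilon_L$ for any error which is $O(L^{-A})$ for every $A$, uniformly in $t\le t^*$ and in the initial configuration. For $t\le t^*$, Lemma \ref{speed} shows that $X_t^x=X_t^{x,r}$ on all of $\T_L$, except with probability $\epsilon_L$. For large $L$, objects built from the spins and updates in a ball of radius $2\rho$ have the same law on $\T_L$ as on $\Z^d$.

\begin{lemma}\label{upper}
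For $t\le t^*$ we have $\delta_L(t)^2\le C\rho^{2d}L^d\,g(t,\rho)+\epsilon_L$.
\end{lemma}

\begin{proof}
By a greedy coloring, split $\T_L$ into at most $|V(4\rho)|$ classes, such that two sites of the same class are at distance larger than $4\rho$. Suppose first that $x$ and $y$ differ only within one class. Apply Lemma \ref{local}(b) to the balls $V_i(\rho)$ centered at the sites of this class. By \eqref{product} and Lemma \ref{local}(a),
$$\Delta(X_t^{x,r},X_t^{y,r})\le2\sum_i\Delta\big(O^x(t,V_i(\rho)),O^y(t,V_i(\rho))\big)\le2L^dg(t,\rho)+\epsilon_L.$$
For arbitrary $x$ and $y$, change one class at a time and use \eqref{chain}. Finally, $\delta_L(t)^2\le\max_{x,y}\Delta(X^x_t,X^y_t)$.
\end{proof}

\begin{lemma}\label{lower}
For $t\le t^*$ we have $\delta_L(t)\ge1-\exp\{-c(L/\rho)^dh(t,\rho)\}-\epsilon_L$.
\end{lemma}

\begin{proof}
Choose $n=\lfloor L/5\rho\rfloor^d$ balls of radius $\rho$ whose centers are at mutual distance at least $5\rho$. Let $z$ be a constant configuration, and let $\nu$ be the law of $X_{t^*}^{z,r}|_{V(\rho)}$. By Lemma \ref{upper} and Proposition \ref{decay}, $\delta_L(t^*)\le\epsilon_L$. Hence the marginal of $\pi_L$ on the $n$ balls is within $\epsilon_L$ of $\nu^{\otimes n}$.

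Let $\mu_x$ be the law of $X_t^{x,r}|_{V(\rho)}$. There are $x,y$ with $\Delta(\mu_x,\mu_y)\ge h(t,\rho)-\epsilon_L$. By \eqref{chain}, one of them, say $x$, satisfies $\Delta(\mu_x,\nu)\ge h(t,\rho)/8-\epsilon_L$. Start the process on $\T_L$ with a copy of $x|_{V(\rho+r)}$ around each of the $n$ centers. At time $t$ its marginal on the balls is within $\epsilon_L$ of $\mu_x^{\otimes n}$. The second inequality of \eqref{product} concludes the proof.
\end{proof}

Fix $\gamma\in(0,\lambda)$; constants may now depend on $\gamma$. By \eqref{hG} and Proposition \ref{decay},
\begin{equation}\label{hdecay}
h(t,\rho)\le C\rho^{2d}e^{-\gamma t}+\epsilon_L,\qquad t\le t^*.
\end{equation}
So for large $L$ there is a first time $t_L<t^*$ at which
\begin{equation}\label{tL}
h(t_L,\rho)=\rho^{d+1}L^{-d}.
\end{equation}
This time does not depend on $\gamma$, and \eqref{hdecay} gives
\begin{equation}\label{tLup}
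t_L\le(d/\gamma+o(1))\log L.
\end{equation}
By Lemma \ref{lower}, $\delta_L(t_L)\to1$.

Now let $s=(7d/\gamma)\log\rho$. By Proposition \ref{decay}, Proposition \ref{shell} applies with $\eta\le C\rho^{-5d}$. Hence
\begin{equation}\label{after}
g(t_L+s,\rho)\le C\rho^{1-4d}L^{-d}+\epsilon_L .
\end{equation}
Lemma \ref{upper} gives $\delta_L(t_L+s)^2\le C\rho^{1-2d}+\epsilon_L\to0$. Since $\log\rho=4\log\log L+O(1)$ and $\gamma<\lambda$ is arbitrary, we have for every $\varepsilon\in(0,1)$ and large $L$
\begin{equation}\label{window}
t_L\le\tmix^L(\varepsilon)\le t_L+(28d/\lambda+o(1))\log\log L.
\end{equation}
This is the stated bound on the window.

Suppose that $\lambda<\infty$. Since $t_L+s\to\infty$, \eqref{lambda} and \eqref{after} give
$$e^{-(\lambda+o(1))(t_L+s)}\le L^{-d}.$$
Together with \eqref{tLup}, this shows that $t_L/\log L\to d/\lambda$. Cutoff follows from \eqref{window}.

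Suppose that $\lambda=\infty$. Then $t_L/\log L\to0$ by \eqref{tLup}, and the window in \eqref{window} is $o(\log\log L)$. Lemma \ref{analytic} and \eqref{tL} give $t_L\ge c\log\log L$. So cutoff holds in this case as well. In view of Corollary \ref{rate}, Theorem \ref{main1} is proved. \hfill$\bullet$

\section{Proof of Theorem \ref{main2}}

In each case we verify the hypotheses of Theorem \ref{main1}.

\medskip\noindent{\bf Case (a).}
We show, in any dimension, that $\tmix^L(1/4)\le(\log L)^{C_0}$ implies Assumption \ref{F} with $\kappa=1/(C_0+2)$. We may suppose that $t$ is large and that $\rho\le\exp(t^\kappa)$, since otherwise the bound is trivial. Let $r=v(1+t)$ and $L=\lceil4(\rho+r)\rceil$. By Lemma \ref{speed} and the submultiplicativity of $\max_{x,y}\dtv(X^x_t,X^y_t)$ on $\T_L$, the left side in Assumption \ref{F} is at most
$$C\rho^de^{-r}+2^{-\lfloor t/\tmix^L(1/4)\rfloor}.$$
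Here $\log L\le Ct^\kappa$, so $t/\tmix^L(1/4)\ge ct^{2\kappa}$. This proves Assumption \ref{F}, and hence (a).

\medskip
For the other cases we use the following observation. Suppose that, for all configurations $\zeta$ on a set $\Sigma\subset V(\rho)$,
\begin{equation}\label{torus}
\limsup_{L\to\infty}\dtv(\pi_L^\zeta P_t,\pi_L)\le C\rho^Ce^{-t^\kappa}.
\end{equation}
Let $\pi$ be a weak limit point of the periodic extensions of the $\pi_L$. By Lemma \ref{speed}, $\pi$ is stationary, and along the same subsequence the finite dimensional marginals of $\pi_L^\zeta P_t$ converge to those of $\pi^\zeta P_t$. Total variation distance on $\cA^{\Z^d}$ is the supremum of the distances between finite dimensional marginals. So \eqref{torus} implies Assumption \ref{R}.

\medskip\noindent{\bf Case (b).}
We have just seen that Assumption \ref{F} holds. The ratios $\pi_L(x)/\pi_L(m_ix)$ are local functions which do not depend on $L$. Hence the time reversed chain is again of the form \eqref{gen}, with a larger range, and Lemma \ref{speed} applies to it. Let $P_t^*$ be its semigroup. The density of $\pi_L^\zeta$ with respect to $\pi_L$ is
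$$\varphi(x)=\frac{1_{\{x|_\Sigma=\zeta\}}}{\pi_L(\zeta\mid x|_{\Sigma^c})}.$$
It depends only on the spins in $V(\rho+C)$, and it is bounded by $e^{C\rho^d}$. The density of $\pi_L^\zeta P_t$ is $P^*_t\varphi$. Truncation shows that $P_t^*\varphi$ is uniformly within $e^{-t}$ of a function of the spins in $V(\rho')$, where $\rho'=C'(\rho^d+t)$ and $C'$ is large. It is therefore within $2e^{-t}$ of its conditional expectation given these spins. Consequently
$$\dtv(\pi_L^\zeta P_t,\pi_L)\le\dtv\big((\pi_L^\zeta P_t)|_{V(\rho')},\pi_L|_{V(\rho')}\big)+e^{-t}.$$
By Assumption \ref{F} and Lemma \ref{speed}, the upper limit in $L$ of the first term on the right is at most $C(\rho')^Ce^{-t^\kappa}$. This gives \eqref{torus} with a smaller $\kappa$.

\medskip\noindent{\bf Case (c).}
By Pinsker's inequality, it is enough to prove that for nonempty $\Sigma$
\begin{equation}\label{KL}
\KL(\pi_L^\zeta\,|\,\pi_L)\le C|\Sigma|\log(2|\Sigma|).
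\end{equation}
Run the stationary process during $[0,1]$. The left side of \eqref{KL} equals
$$-\E\log\P\big(X_1|_\Sigma=\zeta\;\big|\;X_1|_{\Sigma^c}\big).$$
Consider the updates whose box meets $\Sigma$ and which are not resets centered in $\Sigma$. Let $1-\tau$ be the time of the last of them in $[0,1]$, with $\tau=1$ if there is none. They occur at rate at most $C|\Sigma|$, so $\E\log(1/\tau)\le C\log(2|\Sigma|)$.

Let ${\mathcal F}$ be generated by $X_0$ and by all updates except the resets centered in $\Sigma$ after time $1-\tau$. Then $X_1|_{\Sigma^c}$ is ${\mathcal F}$-measurable. Given ${\mathcal F}$, the omitted resets form Poisson processes on an interval of length $\tau$. Hence
$$\P(X_1|_\Sigma=\zeta\mid{\mathcal F})\ge(c\tau)^{|\Sigma|}.$$
The conditional Jensen inequality now gives \eqref{KL}.

\medskip\noindent{\bf Case (d).}
The laws $\pi_L^\zeta$ and $\pi_L$ can be coupled at Hamming distance at most $|\Sigma|$. By translation invariance and path coupling, see Bubley and Dyer (1997), \cite{BD},
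$$\dtv(\pi_L^\zeta P_t,\pi_L)\le|\Sigma|\,\theta^{\lfloor t/t_0\rfloor}.$$
This gives \eqref{torus} and completes the proof of Theorem \ref{main2}. \hfill$\bullet$

\medskip\noindent{\bf Proof of Corollary \ref{cor}.}
By positivity, the Dirichlet form of the system is at least $b$ times that of the heat bath dynamics of $\pi_L$. So under either hypothesis the system satisfies a uniform logarithmic Sobolev inequality. For a finite chain, reversible or not, such an inequality with constant $\alpha$ implies $\KL(\nu P_t|\pi_L)\le e^{-2\alpha t}\KL(\nu|\pi_L)$, see Theorem 3.6 of Diaconis and Saloff-Coste (1996), \cite{DS}. Thus case (c) applies. For product measures the heat bath inequality holds by tensorization. For the two dimensional Ising measure with $0\le\beta<\beta_c$ it holds on tori, uniformly in $L$, by strong spatial mixing; see Section 2.3 of \cite{LS1}. \hfill$\bullet$

\section{Final comments}

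We have shown that logarithmic mixing implies cutoff for all positive rate systems on the cycle, and for all positive rate systems on $\T_L$ which preserve a Gibbs measure. We have not settled the same implication when $d\ge2$ and the stationary measure is not Gibbs. There we need Assumption \ref{R}, which follows from (c) or (d) of Theorem \ref{main2}. Beyond its consequence, Assumption \ref{F}, it is used only in Case 1 of Proposition \ref{seed}. A proof of that proposition from Assumption \ref{F} alone would therefore settle the remaining case.

We also do not know whether $\lambda=\infty$ can occur, or whether the window is always bounded.

\section{Appendix}

\subsection{The Le Cam divergence}

Let $\xi$ be a uniform sign. For a random element $Z$ put
\begin{equation}\label{info}
\cI(Z)=\E\big(\E[\xi\,|\,Z]\big)^2 .
\end{equation}
If $\mu$ and $\nu$ are the laws of $Z$ given $\xi=1$ and $\xi=-1$, then $\cI(Z)=\Delta(\mu,\nu)$. Being an $f$-divergence, $\Delta$ is jointly convex and decreases under Markov kernels.

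\begin{lemma}\label{lecam}
We have $\dtv^2\le\Delta\le\dtv$ and $|\Delta(\mu,\nu)-\Delta(\mu',\nu)|\le3\dtv(\mu,\mu')$. Moreover,
\begin{equation}\label{chain}
\Delta(\mu_0,\mu_n)\le2n^2\max_j\Delta(\mu_{j-1},\mu_j),
\end{equation}
\begin{equation}\label{product}
\Delta\Big(\bigotimes_j\mu_j,\bigotimes_j\nu_j\Big)\le2\sum_j\Delta(\mu_j,\nu_j),\qquad
\dtv(\mu^{\otimes n},\nu^{\otimes n})\ge1-e^{-n\Delta(\mu,\nu)/2}.
\end{equation}
\end{lemma}

\begin{proof}
The first bounds hold because $\dtv(\mu,\nu)=\E|\E[\xi|Z]|$ and $|\E[\xi|Z]|\le1$. The Lipschitz bound holds because the partial derivatives of $(p-q)^2/(p+q)$ lie in $[-3,1]$. Let ${\rm He}(\mu,\nu)=1-\int\sqrt{d\mu\, d\nu}$. Then ${\rm He}\le\Delta\le2\,{\rm He}$, since $p+q\le(\sqrt p+\sqrt q)^2\le2(p+q)$. The remaining bounds follow because $\sqrt{\rm He}$ is a metric and $1-{\rm He}$ is multiplicative over products.
\end{proof}

\subsection{Comparison with erasures}

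The following is a form of the comparison of \cite{PW}, with the contraction coefficient bounded as in \cite{OP}.

\begin{lemma}\label{erase}
Let $S$ be a random element and let $U_1,\dots,U_k$ take finitely many values. Suppose that, given $(\xi,S,U_1,\dots,U_k)$, the elements $Y_1,\dots,Y_k$ are independent, with laws $K_j(S,U_j)$. Suppose that $\Delta(K_j(s,u),K_j(s,u'))\le\eta/2$ for all $j,s,u,u'$. If $k=1$, then
\begin{equation}\label{one}
\cI(S,Y_1)\le\cI(S)+\eta\,[\cI(S,U_1)-\cI(S)].
\end{equation}
For general $k$ and $\eta\le1$,
$$\cI(S,Y_1,\dots,Y_k)\le\sum_{J\subset\{1,\dots,k\}}\eta^{|J|}(1-\eta)^{k-|J|}\,\cI\big(S,(U_j)_{j\in J}\big).$$
\end{lemma}

\begin{proof}
Let $k=1$, drop the index, and condition on $S$. Put $f(U)=\E[\xi\,|\,S,U]$, so that $\E[\xi\,|\,S,Y]=\E[f(U)\,|\,S,Y]$. Let $p$ be the law of $U$. Let $K_u$ be the density of $Y$ given $U=u$ with respect to a common dominating measure, and let $\bar K=\sum_up_uK_u$. Then
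$$\E\,\Var(f(U)\,|\,Y)=\frac12\sum_{u,u'}p_up_{u'}(f(u)-f(u'))^2\int\frac{K_uK_{u'}}{\bar K}.$$
By the Cauchy--Schwarz inequality, the integral is at least
$$\Big(\int\sqrt{K_uK_{u'}}\Big)^2\ge1-2\,{\rm He}(K_u,K_{u'})\ge1-\eta .$$
Hence $\Var(\E[f(U)|Y])\le\eta\,\Var f(U)$. Averaging over $S$ gives \eqref{one}.

For general $k$, apply \eqref{one} to $Y_1$ with $(S,Y_2,\dots,Y_k)$ in the role of $S$. In each of the two resulting terms apply it to $Y_2$, with all the other observed variables in the role of $S$, and continue in this way up to $Y_k$.
\end{proof}

\subsection{A lower bound valid for every system}

\begin{lemma}\label{analytic}
There is $C$ such that $h(t,\rho)\ge\exp(-e^{C(1+t)})$ for all $t\ge0$ and $\rho\ge1$.
\end{lemma}

\begin{proof}
Let $f(x)=1_{\{x(0)=a\}}$. Choose $x,y$ with $x(0)=a\ne y(0)$, and put $\phi(t)=P_tf(x)-P_tf(y)$. Then $\phi(0)=1$, and $|\phi|\le\sqrt{h(t,\rho)}$ on $[t,\infty)$.

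In the expansion of $\cL^kf$, a term vanishes unless each new box meets the origin or one of the earlier boxes. There are at most $Cj$ choices at the $j$-th step, so $\|\cL^kf\|_\infty\le C^kk!$. Hence $|\phi^{(k)}|\le2C^kk!$ on $[0,\infty)$. It follows that, for some $\sigma>0$, $\phi$ extends analytically to the $3\sigma$-neighborhood of $[0,\infty)$ in the complex plane, with $|\phi|\le4$ there.

By the two constants theorem there is an absolute $\beta\in(0,1)$ with the following property. An analytic function which is bounded by $1$ on the disc of center $\tau$ and radius $3\sigma$, and by $\varepsilon\le1$ on $[\tau,\tau+\sigma]$, is bounded by $\varepsilon^\beta$ on $[\tau-\sigma,\tau]$. Apply this to $\phi/4$ at $\tau=t,t-\sigma,\dots$, until the origin is reached. We obtain
$$\tfrac14\le h(t,\rho)^{\beta^{\lceil t/\sigma\rceil}/2},$$
which proves the lemma.
\end{proof}

\end{document}
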